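\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\Log}{\mathsf{L}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hom}{\mathrm{Hom}}
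\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ol}{\overline}
\newcommand{\dega}{\widehat{\deg}}

\begin{document}
\title{Modular heights of non-proper PEL Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the modular heights of PEL Shimura varieties of types A and C, with no properness assumption. For the Hilbert--Siegel modular variety of any genus over any totally real field, we obtain an exact formula in logarithmic derivatives of Dedekind zeta functions. For a general simple PEL datum, of any signature, we obtain a formula in Artin $L$-functions of the shape predicted by Maillot and R\"ossler, up to rational multiples of logarithms of primes. The only modular height taken as an input is that of the modular curve.
\end{abstract}

\tableofcontents

\section{Introduction}
The purpose of this paper is to evaluate the modular height of a PEL Shimura variety of type A or C. Guo \cite{Guo} determined the Kodaira--Spencer map over integral models of a large class of such varieties. In the proper case he deduced the difference between the heights defined by the Hodge bundle and by the canonical bundle. This leaves open the value of either height. Moreover, most of the varieties in his class are not proper, and their metrics are singular along the boundary. We compute the heights themselves, and we allow a boundary.

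\subsection{Main results}
All varieties are over $\ol\QQ$, and arithmetic intersection numbers are divided by the degree of a field of definition. If $\ol L$ is a metrized line bundle on a compactification $\ol X$ of a variety $X$ of dimension $n$, we put
\begin{equation*}
    h_{L}(X)=\frac{\hat c_1(\ol L)^{n+1}\cdot\ol X}{(n+1)\deg_L\ol X}.
\end{equation*}
The meaning of the numerator for singular metrics is recalled in Section \ref{sec intersection}. We write $\CH_j=1+\frac12+\cdots+\frac1j$, with $\CH_0=0$.

Let $F$ be a totally real field of degree $d$ and discriminant $D_F$. Let $\Lambda$ be a projective $\CO_F$-module of rank $2g$, with an alternating form that identifies $\Lambda$ with $\Hom_{\CO_F}(\Lambda,\mathfrak c)$ for some fractional ideal $\mathfrak c$. A neat congruence subgroup $\Gamma\subset\mathrm{Sp}(\Lambda)$ defines the Hilbert--Siegel modular variety $X=\Gamma\backslash\mathfrak H_g^d$, with an abelian scheme $A$ whose first cohomology is $\Lambda$. The Hodge line bundle $\underline\omega_A$ has the integral structure given by semi-abelian reduction, and the Faltings metric
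\begin{equation*}
    \lVert\alpha\rVert^2=(2\pi)^{-dg}\Big|\int_{A_x(\CC)}\alpha\wedge\bar\alpha\Big|.
\end{equation*}

The coefficients in our formula come from the Lagrangian Grassmannian $\mathrm{LG}_g$, of dimension $N=g(g+1)/2$. Its cohomology ring is $\QQ[c_1,\dots,c_g]/(\ch_2,\ch_4,\dots,\ch_{2g})$, where the $c_i$ are the Chern classes of the universal quotient. For $j>N$ we can therefore write $c_1^j=\sum_{k=1}^g2\,\ch_{2k}\,Q_{j,k}$ in the polynomial ring. With $\langle Q\rangle=\int Q/\int c_1^N$, put
\begin{equation*}
    \alpha_k=\frac{\langle Q_{N+1,k}\,\ch_{2k-1}\rangle}{N+1},\qquad
    \beta_k=\frac{(N!)^2\,\langle Q_{N+2k,k}\rangle\,\langle c_1^{N+1-2k}\ch_{2k-1}\rangle}{(N+2k)!\,(N+1-2k)!}.
\end{equation*}
These rational numbers depend only on $g$ and $k$. Finally, put
\begin{equation*}
    Z_k(F)=\frac{\zeta_F'(1-2k)}{\zeta_F(1-2k)}+\frac12\log D_F+\frac d2\CH_{2k-1}.
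\end{equation*}

\begin{theorem}[Hilbert--Siegel varieties]\label{main1}
For every $g$, $F$ and $\mathfrak c$, we have
\begin{equation*}
    h_{\underline\omega_A}(X)=-\sum_{k=1}^g\Big((\alpha_k-\beta_k)\,Z_k(F)+d\,\beta_k\,Z_k(\QQ)\Big).
\end{equation*}
\end{theorem}

This is an equality of real numbers. It includes the contributions of the prime $2$ and of the primes ramified in $F$.

Now let $X$ be a connected component, of dimension $n>0$ and neat level, of a PEL Shimura variety of type A or C attached to a simple algebra $B$ with center $E$. Let $\omega$ be the logarithmic canonical bundle of a smooth toroidal compactification. Its Petersson metric is the invariant metric for which the exterior product of the independent $\mathrm dU_{ij}$ has norm one at the origin of the bounded realization $\{1-U^*U>0\}$. On tube domains this is the metric of \cite{Guo}. The height $h_\omega(X)$ is independent of the integral model modulo
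\begin{equation*}
    \Log=\textstyle\sum_p\QQ\log p\qquad\text{(finite sums)}.
\end{equation*}

For $\sigma:E\to\ol\QQ$, Morita equivalence turns the $\sigma$-part of the Hodge bundle into a bundle $\EE_\sigma$. The rank $m$ of $\HH_\sigma=\EE_\sigma\oplus\EE_{\bar\sigma}^\vee$ does not depend on $\sigma$. Let $\Phi$ be a set of representatives of the embeddings modulo complex conjugation. The cohomology ring of the compact dual $\check X$ is the polynomial ring in the Chern classes of all the $\EE_\sigma$, modulo the regular sequence $\ch_l(\HH_\sigma)$. Here $\sigma\in\Phi$ and $1\le l\le m$, with $l$ even in type C. Using the expression \eqref{KS} for $c_1(\omega)$, write
\begin{equation*}
    c_1(\omega)^{n+1}=\sum_{l,\sigma}\ch_l(\HH_\sigma)\,Q_{l,\sigma}.
\end{equation*}
Let $\chi_l$ be the average over conjugacy classes of the function
\begin{equation*}
    \mathrm{Gal}(\ol\QQ/\QQ)\ni\delta\longmapsto
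    \frac{\sum_{\sigma\in\Phi}\int_{\check X}Q_{l,\sigma}\,\ch_{l-1}(\EE_{\delta^{-1}\sigma})}{(n+1)\int_{\check X}c_1(\omega)^n}.
\end{equation*}
We extend logarithmic derivatives of Artin $L$-functions linearly to class functions.

\begin{theorem}[Types A and C]\label{main2}
Whether or not $X$ is proper, we have
\begin{equation*}
    h_\omega(X)\equiv-\sum_{l\ge2}\left(\frac{L'(1-l,\chi_l)}{L(1-l,\chi_l)}+\frac12\CH_{l-1}\,\chi_l(1)\right)\pmod{\Log}.
\end{equation*}
\end{theorem}

For the varieties treated in \cite{Guo}, his isometry converts this into a formula for the Hodge bundle. We do not determine the element of $\Log$ in Theorem \ref{main2}, and we do not treat type D.

\subsection{Examples and earlier work}
The first coefficients in Theorem \ref{main1} are as follows.
\begin{equation*}
\begin{array}{c|c|c}
g&(\alpha_1,\dots,\alpha_g)&(\beta_1,\dots,\beta_g)\\ \hline
1&1/2&1/6\\
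2&(1/2,\ 1/2)&(3/10,\ 1/70)\\
3&(4/7,\ 5/14,\ 4/7)&(3/7,\ 1/42,\ 1/231)
\end{array}
\end{equation*}
For instance, in genus two we obtain
\begin{equation*}
    h_{\underline\omega_A}(X)=-\tfrac15Z_1(F)-\tfrac{17}{35}Z_2(F)-\tfrac{3d}{10}Z_1(\QQ)-\tfrac d{70}Z_2(\QQ).
\end{equation*}

The case $g=d=1$ is the formula of Bost and K\"uhn \cite{Kuh}, which we use. Two other known cases give independent checks. For $(g,d)=(1,2)$ we find
\begin{equation*}
    3h_{\underline\omega_A}(X)=-\Big(\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\frac{\zeta'(-1)}{\zeta(-1)}+\frac32+\frac12\log D_F\Big),
\end{equation*}
which Bruinier--Burgos--K\"uhn \cite[Theorem B]{BBK} proved for prime $D_F$. For $(g,d)=(2,1)$ we find $4h_{\underline\omega_A}(X)=-(2\frac{\zeta'(-3)}{\zeta(-3)}+2\frac{\zeta'(-1)}{\zeta(-1)}+\frac{17}6)$, which Jung--von Pippich \cite{JP} proved up to rational multiples of $\log2$ and $\log3$.

Other modular heights are known for Shimura curves \cite{KRY,Yuan}, for orthogonal groups over $\QQ$ modulo $\Log$ \cite{Hor}, and for unitary groups of signature $(n,1)$ at one place and definite at the others \cite{BH,Guo3}. For a Shimura curve over $F$, Theorem \ref{main2} gives $-\frac1d\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac12$, in agreement with \cite{Yuan}. Those works rely on special divisors, which a general PEL Shimura variety does not have.

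The general shape of the answer is predicted by Maillot and R\"ossler \cite{MR}, and Feng--Yun--Zhang \cite{FYZ} proved an analogue for shtukas. K\"ohler \cite{Koh} proved an arithmetic proportionality principle for abelian schemes. It concerns the whole Hodge bundle and does not include the boundary. Our results are about intersection numbers; we do not prove the conjecture of \cite{MR} in arithmetic Chow groups.

\subsection{Idea of the proof and organization}
At each prime $p\le T$ we replace the lattice in $\EE_\sigma$ by the image of the Hodge--Tate map. These lattices appear in the work of Pilloni--Stroh \cite{PS}, and related $p$-adic norms are used to define heights in \cite{PST}. We show that, after a rescaling, the resulting arithmetic Chern numbers tend to a fixed multiple of those of the compact dual as $T\to\infty$. Returning to the original lattice at $p$ produces the Euler factor at $p$. This local computation is modeled on the Frobenius arguments of \cite{EV,FYZ}.

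The comparison with the compact dual comes from the arithmetic Hodge index theorem. It shows that certain normalized heights are asymptotically the same on all subvarieties, including those that meet the boundary. They can thus be evaluated on a product of modular curves. In type A this determines all the numbers we need. In type C we combine it with a theorem of Esnault--Viehweg and an algebraic lemma.

In $\S$\ref{sec intersection} we set up intersection numbers for singular metrics. In $\S$\ref{sec HT} we construct the Hodge--Tate lattices up to the boundary and compare them with the usual ones. In $\S$\ref{sec index} we apply the Hodge index theorem. In $\S$\ref{sec dual} we make the comparison with the compact dual and prove the main theorems.

\section{Intersection numbers with singular metrics}\label{sec intersection}
We define the intersection numbers by truncation, and isolate the classes whose heights depend only on rational equivalence. Archimedean conditions are imposed at every embedding $\ol\QQ\to\CC$, and archimedean integrals are averaged over these embeddings. We write $\ol\CV(t)$ for $\ol\CV$ with its metric multiplied by $e^{-t}$. The letters $C,c$ denote positive constants that may change from line to line.

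\begin{definition}
A model of a vector bundle on a projective variety $Y$ is a choice of a lattice in each fiber at each finite place of $\ol\QQ$, with the following property. After pull-back to some alteration $Y'\to Y$, these lattices come from a vector bundle on a normal projective flat model $\mathcal Y'$ of $Y'$ over a ring of integers.
\end{definition}

Intersection numbers are computed on $\mathcal Y'$ and divided by the degree of the alteration. By special fibers we mean those of a sufficiently large $\mathcal Y'$. Changing a model changes an intersection number by an element of $\Log$. Its coefficient at $p$ depends only on the lattices above $p$.

\subsection{Line bundles}
Let $Y$ be smooth and projective, and let $\partial\subsetneq Y$ be the zero set of a tuple $s_\partial$ of sections of an ample bundle. Put $\varrho=2-\log\lVert s_\partial\rVert$, where $\lVert s_\partial\rVert\le1$. A projective variety $W\to Y$ is \emph{interior} if its image is not contained in $\partial$.

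Write a metric on a line bundle as $e^{-\phi}$ times a smooth reference metric. We call it \emph{admissible} if the potential $\phi$ is quasi-plurisubharmonic, smooth outside $\partial$, and satisfies $\phi\ge-C\log\varrho$. An \emph{approximation} of $\phi$ is a sequence of continuous potentials $\phi^j$, with $dd^c\phi^j$ uniformly bounded below, such that
\begin{equation*}
    |\phi^j|\le Cj,\qquad \sup_{\varrho\le e^{cj}}|\phi^j-\phi|\longrightarrow0.
\end{equation*}
The truncations $\max(\phi,-j)$ are an example.

\begin{lemma}\label{line lemma}
Let $\ol L_0,\dots,\ol L_n$ be line bundles with models and admissible metrics, and let $W$ be normal and interior of dimension $n$.
\begin{enumerate}
\item The numbers $\ol L{}_0^{\,j}\cdots\ol L{}_n^{\,j}\cdot W$ formed with approximations have a limit $\ol L_0\cdots\ol L_n\cdot W$, which is multilinear and independent of the approximations. For truncations the error is $O(e^{-cj})$, and the truncation levels may also tend to infinity separately.
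\item The form $\mu=c_1(\ol L_1)\cdots c_1(\ol L_n)$ is integrable outside $\partial$, with integral $L_1\cdots L_n\cdot W$.
\item Let $\ol M$ have a continuous quasi-plurisubharmonic potential, and let $s$ be a rational section on $W$ whose divisor has only interior components. Then
\begin{equation*}
    \ol M\,\ol L_1\cdots\ol L_n\cdot W=\ol L_1\cdots\ol L_n\cdot\mathrm{div}(s)-\int\log\lVert s\rVert\,\mu,
\end{equation*}
where $\mathrm{div}(s)$ includes the vertical components.
\end{enumerate}
\end{lemma}

\begin{proof}
After adding a fixed positive bundle, we may assume that all metrics are semipositive. Let $\mu'$ be a mixed Monge--Amp\`ere measure of continuous potentials bounded by $Cj$. The Chern--Levine--Nirenberg inequality gives $\int\varrho\,\mu'\le Cj$, hence
\begin{equation*}
    \mu'(\{\varrho\ge e^{cj}\})\le Cje^{-cj}.
\end{equation*}
Replacing one potential $\phi'$ by $\phi''$ changes the intersection number by $\int(\phi''-\phi')\mu'$. Consecutive truncations agree on $\{\varrho<e^{cj}\}$, which gives the convergence and its rate. The same estimate compares any approximation with the truncations. The numbers increase with the potentials, so the levels may be separated. This proves (1). The measures $\mu_j$ of the truncations converge to $\mu$ in total variation, which proves (2).

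For (3), we may assume that $\ol M$ is ample with a smooth positive metric, and that $s$ is regular with $u=\log\lVert s\rVert\le0$. The formula holds for the truncations, so it suffices to show that $u$ is uniformly integrable for the $\mu_j$. Put $u_R=\max(u,-R)$, and let $\ol M_R$ be the semipositive bundle obtained by multiplying the metric by $e^{-u_R}$. Put $b_j=\ol L{}_1^{\,j}\cdots\ol L{}_n^{\,j}\cdot\mathrm{div}(s)$. Then
\begin{equation*}
    0\le e(j,R):=\int(u_R-u)\mu_j=\ol M_R\,\ol L{}_1^{\,j}\cdots\ol L{}_n^{\,j}\cdot W-b_j.
\end{equation*}
The first term on the right decreases with $j$, so $e(j,R)\le e(j_0,R)+b_{j_0}-b_j$ for $j\ge j_0$. The sequence $b_j$ converges by (1). Choosing first $j_0$ and then $R$ makes this bound uniformly small.
\end{proof}

The limit is the finite-energy intersection number. For the Hodge line bundle it agrees with the number defined in \cite{Kuh,BKK}; see \cite[Section 4]{BF}.

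\subsection{Vector bundles and flat classes}
For a bundle $\CV$ of rank $r$, let $\PP(\CV)$ classify quotients of rank one, and let $\eta=\CO(1)$. The Segre classes are defined by $s(\CV)=1/c(\CV^\vee)$. If $Q$ is a polynomial in Chern classes, $\hat Q$ denotes the same polynomial in the arithmetic Chern classes of \cite{GS}. For smooth metrics, Mourougane \cite{Mou} proved that
\begin{equation}\label{Segre}
    \hat\eta^{\,r-1+j}\hat Q\cdot\PP(\CV|_W)=\hat s_j(\ol\CV)\,\hat Q\cdot W+\int_W\rho_j(\CV)\,Q,
\end{equation}
where $\rho_j$ is a polynomial in Chern classes depending only on $r$ and $j$. Thus every arithmetic Chern number is a universal combination of geometric Chern numbers and of intersection numbers of line bundles on fiber products of projective bundles.

Call a metric on $\CV$ admissible if the induced metric on $\eta$ is. Let $h$ be the dual Hermitian form and $h_0$ a smooth one. The continuous forms $\exp(-e^{-j}\varrho)h+e^{-2j}h_0$ induce an approximation on $\eta$. Each of them is a uniform limit of smooth Hermitian forms whose potentials have $dd^c$ bounded below: one convolves in charts and glues by \cite[Lemma 3.5]{Dem}. By \eqref{Segre} and Lemma \ref{line lemma}, arithmetic Chern numbers therefore extend by continuity to admissible metrics. Formula \eqref{Segre}, the projection formula and the Whitney formula for orthogonal sums remain valid.

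\begin{definition}
A class $\hat P$ of degree $k$ on $Y$ is flat if its Chern form vanishes outside $\partial$, and $P$ has degree zero on every $k$-dimensional subvariety of the special fibers.
\end{definition}

\begin{lemma}\label{flat lemma}
If $\hat P$ is flat of degree $k$, then $Z\mapsto\hat P\cdot Z$, defined on interior subvarieties, induces a linear form on $\mathrm{CH}_{k-1}(Y)_\QQ$. For $W$ interior and $\hat Q$ of complementary degree,
\begin{equation*}
    \hat P\hat Q\cdot W=\hat P\cdot(Q\cap[W]).
\end{equation*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{line lemma}(3) on the fiber products that express $\hat P$. The integral and the vertical terms vanish by flatness. Thus $\hat P\,\ol M\cdot W$ is the value of $\hat P$ on the horizontal part of $\mathrm{div}(s)$. In particular it is independent of the metric on $M$, and the same equality holds for admissible $\ol M$.

By the moving lemma \cite[Part I, Chapter II, $\S$3.5]{Lev}, the Chow group is generated by interior subvarieties. The relations are $W_0-W_\infty$, for $W\subset Y\times\PP^1$ whose fibers at $0$ and $\infty$ have only interior components. Taking for $M$ the pull-back of $\CO_{\PP^1}(1)$ proves the first assertion. For the second, express $\hat Q$ by \eqref{Segre} and cut successively by general rational sections. The geometric terms vanish because the form of $P$ does.
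\end{proof}

\section{Hodge bundles and Hodge--Tate lattices}\label{sec HT}
We first reduce to families without a division algebra and record the properties of their Hodge bundles. We then construct a second integral structure and compute its effect on Chern characters.

\subsection{Split families}
A \emph{split family} is a connected PEL Shimura variety $X$ of neat level with $B=E$, together with an abelian scheme $A$ with $\CO_E$-action. Here $E=F$ in type C, and $E/F$ is a CM extension in type A. The lattice $\Lambda=H^1(A_x,\ZZ)$ has rank $m$ over $\CO_E$, and the polarization gives it an $E$-valued skew-Hermitian form $\psi$. In type C we require $\Lambda\cong\Hom_{\CO_F}(\Lambda,\mathfrak c)$ as in the introduction. In type A we allow any lattice and put $\mathfrak c=\CO_F$. A prime $p$ is \emph{good} if it is unramified in $E$ and $\mathrm{Tr}_{E/\QQ}\psi$ is perfect on $\Lambda\otimes\ZZ_p$.

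Let $\ol X$ be a smooth projective toroidal compactification, with boundary $\partial$. The cotangent bundle at the origin of the semi-abelian extension of $A$ is $\EE=\bigoplus_\sigma\EE_\sigma$. We give it the Hodge metric
\begin{equation*}
    \lVert\alpha\rVert^2=(2\pi)^{-1}\Nm(\mathfrak c)^{-1/d}\,|\mathrm{Tr}_{E/\QQ}\psi(\alpha,\bar\alpha)|.
\end{equation*}
By Gabber's lemma \cite{Del}, semi-abelian reduction defines a model of $\EE$. Order the embeddings, and let $\EE_{\ge\sigma}$ be the saturated sublattice with generic fiber $\bigoplus_{\tau\ge\sigma}\EE_\tau$, as in \cite{PR}. These are subbundles after a blow-up. We call $\EE_{\ge\sigma}/\EE_{>\sigma}$ the \emph{standard model} of $\EE_\sigma$, and write $\ol\EE_\sigma$ for the resulting metrized bundle.

\begin{lemma}\label{archimedean}
Let $X$ be a split family.
\begin{enumerate}
\item The metric on $\EE_\sigma$ is admissible, and its Chern forms satisfy the cohomological relations of the compact dual. On $\PP(\EE_\sigma)$, the form $c_1(\ol\eta)$ is semipositive and $c_1(\ol\eta)^m=0$.
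\item In type C, $\underline\omega_A$ with the Faltings metric is $\big(\bigotimes_\sigma\det\ol\EE_\sigma\big)(\frac g2\log D_F)$.
\item In type A, $\hat c_1(\ol\HH_\sigma)$ is represented by a vertical divisor and constants at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithmic growth and the relations are due to Mumford \cite{Mum}. At the point of $\PP(\EE_\sigma)$ given by a unit vector $e$, Griffiths' formula writes $c_1(\ol\eta)$ as the Fubini--Study form of the fiber plus a positive multiple of $w\mapsto\lVert\mathrm{KS}_w(e)\rVert^2$. Here $\mathrm{KS}_w(e)\in\EE_{\bar\sigma}^\vee$ is the Kodaira--Spencer image. This form is semipositive of rank at most $m-1$. By its growth, the potential extends plurisubharmonically across the boundary. This proves (1).

For (2), the covolume of $\Lambda\cong\CO_F^g\oplus\mathfrak c^g$ for the symplectic volume of $\mathrm{Tr}\,\psi$ is $D_F^g\Nm(\mathfrak c)^g$. For (3), $\det\HH_\sigma$ is the determinant of the $\sigma$-part of the logarithmic de Rham bundle. Its monodromy consists of roots of unity, hence is trivial by neatness. A horizontal generator over $\ol\QQ$ has constant norm at each infinite place.
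\end{proof}

\subsubsection*{Reduction of a general PEL datum}
Let $X$ be as in Theorem \ref{main2}. Choose a totally real extension $F'$ of the real subfield of $E$ such that $E'=EF'$ splits $B$. The Serre tensor product of $A$ with $\CO_{F'}$ is isogenous to a power of an abelian scheme with $\CO_{E'}$-action. After a finite cover, the latter is pulled back from a split family $X'$ with $\mathfrak c=\CO_{F'}$. If $\sigma'$ extends $\sigma$, then $\EE_{\sigma'}$ pulls back to $\EE_\sigma$. We fix an extension of each $\sigma\in\Phi$, keep the same letter for it, and regard a suitable compactification $\ol X$ as an interior variety over $\ol X{}'$.

The Kodaira--Spencer map identifies $\Omega^1_{\ol X}(\log\partial)$ with the sum over $\Phi$ of $\mathrm{Sym}^2\EE_\sigma$ in type C, and of $\EE_\sigma\otimes\EE_{\bar\sigma}$ in type A. In orthonormal bases at the origin of the bounded domain, the Hodge filtration is the graph of $U$. Products of basis vectors therefore map to the $\mathrm dU_{ij}$, up to scalars of modulus one. Up to the choice of models, we obtain
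\begin{equation}\label{KS}
    \hat c_1(\ol\omega)=\begin{cases}
    \sum_{\sigma\in\Phi}(g+1)\,\hat c_1(\ol\EE_\sigma),&\text{in type C, where }m=2g,\\[1mm]
    \sum_{\sigma\in\Phi}\big(m\,\hat c_1(\ol\EE_\sigma)-\mathrm{rank}(\EE_\sigma)\,\hat c_1(\ol\HH_\sigma)\big),&\text{in type A}.
    \end{cases}
\end{equation}
The exact integral form of this identity for tube domains is the subject of \cite{Guo}.

\subsection{Hodge--Tate lattices up to the boundary}
Fix a split family, an interior variety $W\to\ol X$ and a prime $p$. Let $\CW$ be a normal projective model of an alteration of $W$. We assume that $A$ and $A^\vee$ extend to semi-abelian schemes $\CA$ and $\CA'$ over $\CW$, and that the standard models are vector bundles on it. Let $\CW^+$ be the normalization of $\CW$ in an algebraic closure of its function field. Over $\CW^+$ the degeneration causes no loss of $p$-power torsion.

\begin{lemma}\label{p divisible}
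The generic fiber of $A[p^\infty]$ extends to a $p$-divisible group $G$ over $\CW^+$, functorially in $\CA$, with the same $p$-adic cotangent space as $\CA$. The Weil pairing identifies $G^\vee$ with the group attached to $\CA'$.
\end{lemma}

\begin{proof}
The local rings of $\CW^+$ are strictly henselian. Hence near any point, the quasi-finite flat group $\CA[p^k]$ has a finite open subgroup $G^f_k$ with the same fiber at that point. Let $G_k$ be the disjoint union of the translates $a+G^f_k$, where $a$ runs through the generic points of $A[p^k]$ modulo those of $G^f_k$. If one finite open subgroup contains another, it is a disjoint union of translates of the smaller one, since its generic points extend to sections. The $G_k$ therefore glue. Over each local ring, $G=\varinjlim G_k$ is the product of the $p$-divisible group $G^f$ and a constant one.

The groups $G^f$ and $G'^f$ are already defined over a strict henselization of $\CW$, which is noetherian and normal. The Weil pairing between them extends by Tate's theorem \cite{Tate}. Pairing with a fixed generic point gives a generic point of a finite Cartier dual, which extends by normality. We obtain a homomorphism $G'\to G^\vee$ that is generically an isomorphism. The two groups have the same height and dimension, hence the same discriminants \cite[Proposition 2]{Tate}. Thus it is an isomorphism.
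\end{proof}

\subsubsection*{The Dieudonn\'e module}
Let $R$ be the $p$-adic completion of the ring of an affine open subset of $\CW^+$. It is perfectoid and $p$-torsion free. Let $\mathbf A=W(R^\flat)$, with Frobenius $\varphi$ and Fontaine's map $\theta:\mathbf A\to R$. Fix $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and put
\begin{equation*}
    \mu=[\epsilon^{1/p}]-1,\qquad\xi=\varphi(\mu)/\mu,\qquad a=\theta(\mu)=\zeta_p-1.
\end{equation*}
Then $\xi$ generates $\ker\theta$. We use the following facts of prismatic Dieudonn\'e theory \cite[Section 4]{ALB}; see also \cite[Proposition 3.51]{Mon}.
\begin{enumerate}[(i)]
\item There is a contravariant functor $G\mapsto M(G)$, compatible with base change, to projective $\mathbf A$-modules of rank equal to the height. It comes with a Frobenius, whose linearization is injective with image $\varphi M\supset\xi M$.
\item There are functorial isomorphisms $M/\varphi M\cong\omega_G$ and $\varphi M/\xi M\cong\Lie\,G^\vee$.
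\item We have $M(\QQ_p/\ZZ_p)=\mathbf A$, and $\epsilon$ identifies $M(\mu_{p^\infty})$ with $\mu\mathbf A$.
\end{enumerate}
Put $M=M(G)$ and $\TT=\Hom(G,\mu_{p^\infty})\cong\Lambda\otimes\ZZ_p$. Through $\epsilon$, the module $\TT$ is dual to $\Hom(\QQ_p/\ZZ_p,G)$. Functoriality gives $\varphi$-equivariant inclusions
\begin{equation}\label{sandwich}
    \mu(\TT\otimes\mathbf A)\subset M\subset\TT\otimes\mathbf A.
\end{equation}
Let $\HT:\TT\otimes R\to\EE\otimes R$ be the Hodge--Tate map $f\mapsto f^*(\mathrm dt/t)$. Again by functoriality, and up to units, the map $M\to\EE\otimes R$ is induced by $a^{-1}\HT$, and $\Lie\,G^\vee\to\TT\otimes R$ is the transpose of the Hodge--Tate map of $G^\vee$. In particular, the image of $\HT$ contains $a\EE$.

Finitely presented modules killed by a power of $p$ glue over $\CW^+$ and descend to a finite cover of $\CW$. This applies to all the lattices and torsion modules below, and we enlarge $\CW$ without further comment.

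Put $\TT_\sigma=\TT\otimes_{\CO_E\otimes\ZZ_p,\sigma}R$. The image of $\TT_\sigma$ in $\EE_\sigma[1/p]$ is locally free after a blow-up. At each point it depends only on the semi-abelian fiber, so it defines a model above $p$. We call it the \emph{Hodge--Tate lattice} $\EE^\HT_\sigma$, and put $\HH_\sigma^\HT=\EE_\sigma^\HT\oplus(\EE_{\bar\sigma}^\HT)^\vee$.

If $p$ is good, or if the type is C, then the polarization rescaled by an element of $F$ makes $G$ self-dual. We call this the \emph{self-dual case}.

\begin{lemma}\label{special fiber}
The following statements hold on the special fibers above $p$.
\begin{enumerate}
\item The bundle $\EE_\sigma^\HT$ is a quotient of the trivial bundle of rank $m$. In the self-dual case $c(\HH^\HT_\sigma)=1$.
\item If $p$ is good, then $c(\HH_\sigma)=1$ with rational coefficients for the standard model. If moreover $H$ is a line bundle such that $\EE\otimes H$ and $\EE^\vee\otimes H$ are nef, then $p\eta+H$ is nef on $\PP(\EE_\sigma)$.
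\end{enumerate}
At a good prime we also have $a\EE_\sigma\subset\EE_\sigma^\HT\subset\EE_\sigma$.
\end{lemma}

\begin{proof}
After inverting $p$, the kernel of $\HT$ is $\Lie\,G^\vee$. In the self-dual case we therefore have an exact sequence
\begin{equation}\label{HT sequence}
    0\longrightarrow(\EE^\HT_{\bar\sigma})^\vee\longrightarrow\TT_\sigma\longrightarrow\EE_\sigma^\HT\longrightarrow0.
\end{equation}
The surjection exists in every case, and (1) follows.

For (2), $M/\xi M$ is an extension of $\EE$ by $\EE^\vee$, and $\varphi M/\xi\varphi M$ is an extension of $\EE^\vee$ by $\EE$. Modulo $p$, the second module is the Frobenius pull-back of the first. Hence $\ch_l(\HH_{\mathrm{Fr}\,\sigma})=p^l\ch_l(\HH_\sigma)$, and iteration gives $\ch_l(\HH_\sigma)=0$ for $l>0$. Dually, the Frobenius pull-back of $\EE$ is a quotient of an extension of $\EE^\vee$ by $\EE$. It thus becomes nef after tensoring with $H$. The last assertion follows from \eqref{sandwich}.
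\end{proof}

\subsection{Comparison of the two lattices}
Now localize at a place $v\mid p$ of $\ol\QQ$, with $v(p)=1$. For two lattices $\CV,\CV'$ in one bundle, write $[\CV:\CV']_l$ for the localized class $\ch_l(\CV)-\ch_l(\CV')$ on the special fiber \cite[Chapter 18]{Ful}. We consider it only through its degrees against polynomials in Chern classes of models. The change in an arithmetic intersection number is $\log p$ times the average of these degrees over $v$. The symbol is additive in the quotient $\CV/\CV'$. If this quotient is a vector bundle $\mathcal N$ on the divisor of a nonzero constant $b$, then
\begin{equation}\label{divisor formula}
    [\CV:\CV']_l=v(b)\,\ch_{l-1}(\mathcal N),
\end{equation}
because the normal bundle of the divisor is trivial.

Let $\pi$ be a uniformizer at the prime of $E$ determined by $\sigma$ and $v$, and let $e_\sigma$ be its ramification index. Write $\tau\equiv\sigma^{p^j}$ if $v(\tau(x)-\sigma(x)^{p^j})>0$ for all $x\in\CO_E$. For $\tau\ne\sigma$, put $i(\sigma,\tau)=v(\sigma\pi-\tau\pi)$ if $\tau\equiv\sigma$, and $i(\sigma,\tau)=0$ otherwise. Define $d_\sigma=\sum_{\tau<\sigma}i(\sigma,\tau)$ and
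\begin{equation*}
    \Sigma_{l,\sigma}=\sum_{\tau<\sigma}i(\sigma,\tau)\,\ch_{l-1}(\EE_\tau)+\frac1{e_\sigma}\sum_{j\ge1}p^{-jl}\sum_{\tau\equiv\sigma^{p^j}}\ch_{l-1}(\EE_\tau).
\end{equation*}

\begin{proposition}\label{local formula}
In the self-dual case, for $l\ge2$ we have
\begin{equation*}
    [\HH_\sigma:\HH_\sigma^\HT]_l=\Big(\frac1{p-1}-d_\sigma\Big)\ch_{l-1}(\EE_\sigma)-\Sigma_{l,\sigma}.
\end{equation*}
For $l=1$, the left-hand side is a constant independent of $W$.
\end{proposition}

\begin{proof}
We compare $\TT_\sigma$ with a lattice obtained from $M$ in two ways.

\textbf{Step 1.} Put $\mathbf B=\CO_E\otimes\mathbf A$. Each $\tau$ extends $\theta$ to a map $\theta_\tau:\mathbf B\to R$. Its kernel is generated by the element $\xi_\tau$ that equals $\pi-[(\tau\pi)^\flat]$ on the factor of $\CO_E\otimes W(\ol\FF_p)$ selected by $\tau$, and $1$ on the other factors. Here $\pi$ is a uniformizer of that factor. Up to a unit, $\prod_\tau\xi_\tau=\xi$. For $j\ge1$, and in the first formula for $\tau\ne\sigma$, we have
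\begin{equation}\label{valuations}
    v(\theta_\sigma\xi_\tau)=i(\sigma,\tau),\qquad
    v(\theta_\sigma\varphi^{-j}\xi_\tau)=\begin{cases}1/(e_\sigma p^j),&\tau\equiv\sigma^{p^j},\\0,&\text{otherwise}.\end{cases}
\end{equation}

The module $M$ is projective over $\mathbf B$. Indeed, at a closed point with residue field $k$, the module $M\otimes W(k)$ is torsion free over $\CO_E\otimes W(k)$, and the fiberwise criterion of flatness applies. Let $M_{\ge\tau}$ and $M_{>\tau}$ be the inverse images of $\EE_{\ge\tau}$ and $\EE_{>\tau}$. They form a chain from $M$ to $\varphi M$, whose successive quotients $\EE_\tau$ are projective over $\mathbf B/\xi_\tau$. Hence every member is projective over $\mathbf B$.

Write $|_\sigma$ for base change by $\theta_\sigma$, and put $N_\sigma=M_{\ge\sigma}|_\sigma$. Consider the chain
\begin{equation*}
    M_{\ge\sigma}\subset M\subset\varphi^{-1}M\subset\cdots\subset\varphi^{-J}M\subset\TT\otimes\mathbf A.
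\end{equation*}
Up to $\varphi^{-J}M$, it refines to a chain with quotients $\EE_\tau$ for $\tau<\sigma$, and $\varphi^{-j}\EE_\tau$ for all $\tau$ and $1\le j\le J$. After applying $|_\sigma$, each quotient becomes a vector bundle on the divisor of the constant in \eqref{valuations}. Its $j$-th Frobenius pull-back is $\EE_\tau$, so its $\ch_{l-1}$ is $p^{-j(l-1)}\ch_{l-1}(\EE_\tau)$. By \eqref{divisor formula}, the class $[\varphi^{-J}M|_\sigma:N_\sigma]_l$ is the part of $\Sigma_{l,\sigma}$ with $j\le J$.

\textbf{Step 2.} We show that $[\TT_\sigma:\varphi^{-J}M|_\sigma]_l$ tends to zero for $l\ge1$. Choose a basis of $\TT$ over $\CO_E\otimes\ZZ_p$. Let $\mathfrak d_{i,J}\subset R$ be the image of $\bigwedge^i(\varphi^{-J}M|_\sigma)$ under the projection to the first $i$ coordinates. By \eqref{sandwich}, it contains $(\zeta_{p^{J+1}}-1)^m$, which divides $\sigma\pi$ for large $J$.

Let $f$ be the residue degree at $\pi$. Modulo $\sigma\pi$, the map $\theta_\sigma\circ\varphi^f$ is the $p^f$-th power of $\theta_\sigma$. Thus $\mathfrak d_{i,J}$ is generated by the $p^f$-th powers of generators of $\mathfrak d_{i,J+f}$. On a blow-up where these ideals are invertible, we get $\mathfrak d_{i,J}=\mathfrak d_{i,J+f}^{p^f}$. There $\varphi^{-J}M|_\sigma$ has a filtration with graded pieces $\mathfrak d_{i,J}\mathfrak d_{i-1,J}^{-1}$, and likewise for $J+f$. Replacing $J$ by $J+f$ therefore divides the localized class by $p^{fl}$. We conclude that
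\begin{equation}\label{first comparison}
    [\TT_\sigma:N_\sigma]_l=\Sigma_{l,\sigma}.
\end{equation}

\textbf{Step 3.} We intersect $N_\sigma$ with \eqref{HT sequence}. Its image is $a\EE_\sigma$, and the kernel is $K_\sigma=M_{>\sigma}/\xi_\sigma M_{\ge\sigma}$. Put $\xi_{>\sigma}=\prod_{\tau>\sigma}\xi_\tau$. The submodules $\xi_{>\sigma}M_{>\sigma}/\xi M$ filter $\varphi M/\xi M=\Lie\,G^\vee\cong\EE^\vee$, with locally free graded pieces $\xi_{>\sigma}K_\sigma$.

At a good prime this gives $K_\sigma=\EE_{\bar\sigma}^\vee$. In type C the filtration is dual to that of $\EE$, since both are saturated and they agree after inverting $p$. So in both cases $K_\sigma=b\,\EE_{\bar\sigma}^\vee$ for a nonzero constant $b$, with $b=1$ at a good prime. By \eqref{divisor formula} and \eqref{first comparison},
\begin{equation*}
    [\HH_\sigma:\HH_\sigma^\HT]_l=\frac{\ch_{l-1}(\EE_\sigma)}{p-1}+v(b)\,\ch_{l-1}(\EE_{\bar\sigma}^\vee)-\Sigma_{l,\sigma}.
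\end{equation*}
In type C and for $l=1$, the left side is zero and $\Sigma_{1,\sigma}=g(d_\sigma+\frac1{p-1})$. Hence $v(b)=d_\sigma$. For $l\ge2$ we have $\ch_{l-1}(\EE^\vee_{\bar\sigma})=-\ch_{l-1}(\EE_\sigma)$ numerically on the generic fiber, and the proposition follows.
\end{proof}

\section{An application of the Hodge index theorem}\label{sec index}
For a large integer $T$, let $\ol\EE{}^T_\sigma$ be $\EE_\sigma$ with the Hodge metric, the Hodge--Tate lattices above the primes $p\le T$, and the standard lattices elsewhere. We show that this bundle is nef up to a controlled error. We then deduce that certain normalized heights are asymptotically independent of the subvariety.

\subsection{A logarithmic lower bound}
The following estimate is an application of Bost's slope method.

\begin{lemma}\label{slope}
Let $\CA$ be a semi-abelian scheme over a projective variety $Y$, and let $L$ be a line bundle quotient of its cotangent bundle at the origin. If $h\ge0$ is an ample Weil height on $Y$, then $h_L\ge-C\log(2+h)$ on $Y(\ol\QQ)$.
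\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $(A,\Theta)$ be principally polarized, with $\Theta$ symmetric, and let $\ell\subset\Lie\,A$ be a line. Put $h_A=\max(2,h_{\mathrm{Fal}}(A))$. We claim that $\dega\,\ell\le C\log h_A$, where $C$ depends only on $\dim A$.

The space $V=H^0(A,\Theta^{3k})$, with its Moret-Bailly lattice and $L^2$-metric, is semistable of slope at least $-\frac12h_A-C$; see \cite[$\S$4.2]{Bost}. Let $V_i$ consist of the sections vanishing to order at least $i$ along $\ell$ at the origin. Since $\Theta^{3k}$ separates $k$-jets, the $i$-th derivative gives an isomorphism $V_i/V_{i+1}\to\ell^{-i}$ for $i\le k$.

Its norm is at most $1$ at the finite places, since integral invariant derivations preserve the local ring at the origin. At an infinite place, the Cauchy and mean value inequalities bound its norm by $(Ck)^k\rho^{-\dim A}$. Here $\rho$ is the minimum of $1$ and the injectivity radius. The average of $\rho^{-2}$ is at most $Ch_A$ by the matrix lemma \cite{Aut}. Comparing the slopes of $V$ and $V/V_{k+1}$ gives
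\begin{equation*}
    -\tfrac12h_A-C\le-\tfrac k2\,\dega\,\ell+Ck\log k+Ch_A.
\end{equation*}
Taking $k=\lceil h_A\rceil$ proves the claim.

\textbf{Step 2.} By induction on the dimension, it suffices to prove the lemma on a dense open subset. We may then replace $Y$ by a normal alteration. Thus we may assume that the generic fiber has a split toric part, and that its abelian part is isogenous to a principally polarized variety $A_1$ with a semi-abelian integral model.

The inclusion of the torus and the map to $A_1$ extend over $Y$, the former as a closed immersion \cite[I.2.7, I.2.9]{FC}. If $\omega_{A_1}\to L$ is zero, then $L$ is a quotient of a trivial bundle and $h_L\ge-C$. Otherwise its image is a line bundle $L_1\subset L$ after a blow-up, and $h_L\ge h_{L_1}-C$ on a dense open subset. The Hodge metric of $A_1$ is bounded below by a smooth metric. Hence $h_{A_{1,y}}\le C(1+h(y))$ and $h_{L_1}(y)\ge-\dega\,\ell_y-C$, where $\ell_y=L_{1,y}^{-1}$. Step 1 completes the proof.
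\end{proof}

\subsection{Independence of the subvariety}
Let $X$ be a split family, and let $Y$ be a fiber product of copies of $\PP(\EE_\sigma)$ over $\ol X$. Put $L=\sum a_i\eta_i$ with positive integers $a_i$, and let $\ol L_T$ be its metrization induced by $\ol\EE{}^T_\sigma$.

\begin{proposition}\label{constancy}
Suppose that $\hat c_1(\ol L_T)^{\nu+1}$ is flat for all large $T$, where $\nu\ge1$. Let $Z'$ be an interior variety of dimension $\nu$ with $\deg_LZ'>0$. Then for every $Z\in\mathrm{CH}_\nu(Y)_\QQ$,
\begin{equation*}
    \ol L{}_T^{\,\nu+1}\cdot Z=\frac{\deg_LZ}{\deg_LZ'}\;\ol L{}_T^{\,\nu+1}\cdot Z'+O\Big(\frac{\log T}{\sqrt T}\Big).
\end{equation*}
\end{proposition}

\begin{proof}
We may assume that $Z$ and $Z'$ are distinct interior subvarieties. Choose an irreducible subvariety of dimension $\nu+1$ containing both, and let $W$ be a resolution of it. Replacing $Z$ and $Z'$ by prime divisors of $W$ above them, put
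\begin{equation*}
    M=\CO_W\big((\deg_LZ')Z-(\deg_LZ)Z'\big),
\end{equation*}
with a fixed model and smooth metric. On $W$ we have $ML^\nu=L^{\nu+1}=0$. By Lemma \ref{flat lemma}, we must estimate $\ol M\,\ol L{}_T^{\,\nu+1}$. Fix a sufficiently ample $\ol H$ on $W$, with an ample model, a smooth positive metric and nonnegative heights. Put $\varepsilon=1/T$.

\textbf{Step 1.} We replace the singular metric by a continuous one. Let $\phi$ be the potential of $\ol L_T$. For $x\in W(\CC)$, cut off a local frame of $TL+H$ on a ball of fixed size. Then apply H\"ormander's estimate, with the weight $2T\phi$ plus a logarithmic pole at $x$. This gives a section $s$ of $TL+H$ with $\lVert s(x)\rVert=1$ in the reference metric, and
\begin{equation*}
    \int\lVert s\rVert^2e^{-2T\phi}\le C^T\int e^{-2T\phi}\le C^T\int\varrho^{CT}\le(CT)^{CT}.
\end{equation*}
Since $\phi$ is bounded above, we also get $\sup\lVert s\rVert\le(CT)^{CT}$. Finitely many such sections give a continuous semipositive potential $\chi=\varepsilon\log\max_i\lVert s_i\rVert$ on $L+\varepsilon H$, with $-1\le\chi\le C\log T$. In particular $L$ is nef, and $\deg_LZ'>0$ implies $HL^\nu>0$.

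Let $\ol L$ be $\ol L_T$ with the potential $\max(\phi,\chi-C'\log T)$. This potential lies between $\phi$ and its truncation at level $(C'-C)\log T$. By monotonicity and Lemma \ref{line lemma}(1), for large $C'$ the replacement changes all intersection numbers with $\ol H$ and $\ol M$ by $O(\varepsilon)$.

\textbf{Step 2.} By Lemma \ref{special fiber}, $\ol L+\varepsilon\ol H$ is nef on all special fibers. Here we use part (1) for $p\le T$ and part (2) for $p>T$. The sum over all places of the distances from $\ol L$ to a fixed smoothly metrized model is
\begin{equation*}
    O\Big(\log T+\sum_{p\le T}\frac{\log p}{p-1}\Big)=O(\log T).
\end{equation*}
It follows that all intersection numbers among $\ol L,\ol H,\ol M$ are $O(\log T)$. It also follows from Lemma \ref{slope} that
\begin{equation*}
    h_{\ol L}+\varepsilon h_{\ol H}\ge\varepsilon h_{\ol H}-C\log(2+h_{\ol H})-C\log T\ge-C\log T
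\end{equation*}
at all algebraic points, including those of the boundary. Therefore $\ol N=(\ol L+\varepsilon\ol H)(t)$ is nef for $t=C\log T$.

\textbf{Step 3.} By the arithmetic Hodge index theorem \cite{YZ}, the form $(x,y)=x\,y\,\ol N{}^\nu$ is negative semidefinite on the classes whose generic fiber is orthogonal to $N^\nu$. We can choose $\alpha,\beta=O(\varepsilon)$ so that $x=\ol L-\alpha\ol H$ and $y=\ol M-\beta\ol H$ are such classes. Using $ML^\nu=L^{\nu+1}=0$, we compute
\begin{equation*}
\begin{aligned}
    \ol N{}^{\nu+2}&=\ol L{}^{\nu+2}+O(\varepsilon t),&(x,x)&=\ol L{}^{\nu+2}+O(\varepsilon t),\\
    (y,y)&=O(t),&(x,y)&=\ol M\,\ol L{}^{\nu+1}+O(\varepsilon t).
\end{aligned}
\end{equation*}
The first number is nonnegative and the second is nonpositive. Hence $(x,x)=O(\varepsilon t)$. The Cauchy--Schwarz inequality gives $(x,y)=O(t\sqrt\varepsilon)$, as required.
\end{proof}

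The conclusion is unchanged if the metric of $\ol L_T$ is multiplied by any constant depending on $T$.

\section{Comparison with the compact dual}\label{sec dual}
We first determine the Segre classes of high degree, then all the arithmetic Chern numbers for the Hodge--Tate lattices, and finally return to the standard lattices.

On the Grassmannian over $\ZZ$, give the terms of $0\to\mathcal S\to\CO^m\to\CQ\to0$ the standard metrics. The Bott--Chern computation of \cite{GS,Tam} gives, on any subvariety and for $l\ge1$,
\begin{equation}\label{harmonic}
    \widehat\ch_l(\ol{\mathcal S}\oplus\ol\CQ)\,\hat Q=\frac12\CH_{l-1}\int\ch_{l-1}(\CQ)\,Q.
\end{equation}
In particular $\hat c_1(\ol\CQ)^2=\frac12$ on $\PP^1$. On $\mathrm{LG}_g$ we have $\ol{\mathcal S}\cong\ol\CQ{}^\vee$.

Define $u_T\in\mathbb R$ by requiring $\hat c_1(\ol\EE{}^T(u_T))^2=\frac12\deg\EE$ on a modular curve. On every split family, put
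\begin{equation*}
    \FF_\sigma=\ol\EE{}_\sigma^T(u_T).
\end{equation*}
We write $x_T\sim y_T$ if $x_T-y_T$ is an element of $\Log$ independent of large $T$.

\subsection{Segre classes of high degree}
Let $r$ be the rank of $\CQ$, and put $r'=m-r$. On $\PP(\CQ)$, the bundle $\ol\eta$ is pulled back from $\PP^{m-1}_\ZZ$. Thus $\hat\eta^m\cdot Z$ is a fixed multiple of $\deg_\eta Z$. By \eqref{Segre}, there are real polynomials $\varsigma_i$ such that
\begin{equation}\label{dual Segre}
    \hat s_{r'+i}(\ol\CQ)\,\hat Q=\int\varsigma_i(\CQ)\,Q\qquad(i\ge1)
\end{equation}
on every variety mapping to the Grassmannian. By Poincar\'e duality, the cohomology class $\varsigma_i(\CQ)$ does not change when a trivial summand is added to $\CQ$.

\begin{proposition}\label{Segre relation}
Let $X$ be a split family of type A or a Siegel modular variety, and suppose that $\EE_\sigma$ has rank $r$ with $0<r<m$. There are real numbers $t_T$ such that, for $i\ge1$ and every interior $W$,
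\begin{equation*}
    \hat s_{r'+i}(\FF_\sigma(t_T))\,\hat Q\cdot W\longrightarrow\int_W\varsigma_i(\EE_\sigma)\,Q.
\end{equation*}
Here $Q$ is fixed, but its models and metrics may depend on $T$. In the Siegel case $t_T=0$. In type A, for every $x\in X(\ol\QQ)$,
\begin{equation*}
    \dega\,(\FF_\sigma\oplus\FF_{\bar\sigma}^\vee)(t_T)|_x\sim0.
\end{equation*}
\end{proposition}

\begin{proof}
\textbf{Step 1.} The class $\hat\eta^m$ on $\PP(\FF_\sigma)$ is flat by Lemmas \ref{archimedean} and \ref{special fiber}. Suppose there is an interior $W'$ of dimension $r'$ with $\int_{W'}s_{r'}(\EE_\sigma)>0$. Apply Proposition \ref{constancy} with $\nu=m-1$ and $Z'=\PP(\EE_\sigma|_{W'})$. By Lemma \ref{flat lemma} and \eqref{Segre}, we obtain
\begin{equation}\label{relation with e}
    \hat s_{r'+i}(\FF_\sigma)\,\hat Q\cdot W=\int_W(\varsigma_i+e_T\,s_{r'+i-1})(\EE_\sigma)\,Q+o(1),
\end{equation}
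where $e_T$ is defined by exact equality for $W=W'$, $i=1$ and $Q=1$. Twisting by $t$ adds $mt$ to $e_T$, so we take $t_T=-e_T/m$.

\textbf{Step 2.} Suppose that $W'$ is a product of $r'$ modular curves. Suppose also that $\FF_\sigma|_{W'}$ is the orthogonal sum of their bundles $\FF$ and a constant bundle $\ol\CV_T$. By the definition of $u_T$,
\begin{equation*}
    \hat s_{r'+1}(\FF_\sigma)\cdot W'=\Big(\frac{r'}2+\dega\,\ol\CV_T\Big)\int_{W'}s_{r'}.
\end{equation*}
The same computation on $(\PP^1)^{r'}$, together with \eqref{dual Segre}, shows that $\int_{W'}\varsigma_1=\frac{r'}2\int_{W'}s_{r'}$. Hence $e_T=\dega\,\ol\CV_T$. The locus of products of elliptic curves now proves the Siegel case.

\textbf{Step 3.} In type A, we enlarge the family without changing $r'$. Choose a product $A_1$ of polarized CM abelian varieties with $\CO_E$-action such that $\EE_{\bar\sigma}(A_1)=0$, and such that $\EE_\tau(A_1)$ has rank greater than $r'$ for every $\tau\ne\bar\sigma$. After a finite cover, $A\times A_1$ maps $X$ to the split family $X''$ with lattice $\Lambda''=\Lambda\oplus H^1(A_1,\ZZ)$.

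A Hermitian form of rank at least three that is indefinite at every real place is isotropic. Thus $\Lambda''\otimes\QQ$ is the orthogonal sum of $r'$ hyperbolic planes and of lines whose sum is definite at $\sigma$. This gives a product $W'$ of $r'$ modular curves mapping to $\ol X{}''$. Up to a fixed isogeny, it satisfies the hypothesis of Step 2, and $\FF_{\bar\sigma}|_{W'}$ is the sum of the bundles of the modular curves.

Put $\Delta_T(x)=\dega(\FF_\sigma\oplus\FF_{\bar\sigma}^\vee)|_x$. We obtain \eqref{relation with e} on $X''$, with $e_T\sim\Delta_T(x)$ for interior points $x$ of $W'$. By Lemma \ref{archimedean}(3) and the case $l=1$ of Proposition \ref{local formula}, the same holds for every $x\in X''(\ol\QQ)$. On restriction to $X$, removing the constant summand $\FF_\sigma(A_1)$ subtracts its degree from both $e_T$ and $\Delta_T(x)$. Hence \eqref{relation with e} holds on $X$, and $mt_T+\Delta_T(x)\sim0$.
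\end{proof}

\subsection{Arithmetic Chern numbers}
The Segre classes just computed generate the ideal of relations of a Grassmannian. They do not generate that of $\mathrm{LG}_g$, and the next lemma makes up for this.

\begin{lemma}\label{algebra}
In $\QQ[c_1,\dots,c_g]$, put $c=\sum c_i$, $c^-=\sum(-1)^ic_i$ and $s=1/c^-$. Write $c\,c^-=1+\sum_kq_k$ with $\deg q_k=2k$, and let $I=(q_1,\dots,q_g)$. Then every polynomial of degree $N+1$ lies in $I^2+(s_{g+1},s_{g+2},\dots)$.
\end{lemma}

\begin{proof}
The case $g=1$ is clear, so let $g\ge2$. The quotient by $I$ is $\mathcal R_g=H^*(\mathrm{LG}_g,\QQ)$. It has the square-free monomials as a basis. Hence $\mathcal R_g/(c_g)=\mathcal R_{g-1}$, and the annihilator of $c_g$ is $(c_g)$.

Let $\lambda$ be a linear form in degree $N+1$ that kills the stated ideal. By Poincar\'e duality, $\lambda(q_kQ)=\int u_kQ$ for some $u_k\in\mathcal R_g$ of degree $2k-1$. We must show that $u=\sum u_k$ is zero. Modulo $I^2$ we have $s=c(1-\sum q_k)$. So $\sum_ku_kc_{j-2k}=0$ for $j>g$, which means that $w=uc$ has no component of degree at least $g$. Also $wc^-=u$ has only odd components.

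Let $S$ be the space of $w\in\mathcal R_g$ of degree at most $g-1$ such that $wc^-$ has no even component of positive degree. Take $0\ne w\in S$, with top component $w_j$. If $j+g$ is even, then $w_jc_g=0$, which is impossible because $j<g$. So $j+g-1$ is even, and the component of that degree gives $w_jc_{g-1}=0$ in $\mathcal R_{g-1}$. This forces $j=g-1$ and $w_j\in\QQ c_{g-1}$. Hence $\dim S\le1$.

Now take $w^0=\sum(g-i)c_i$. In terms of Chern roots, $w^0c^-=\sum_a(1+x_a)^{-1}$ in $\mathcal R_g$, and its even part is the constant $g$. Thus $w^0$ spans $S$. Since $u$ has no constant term, we get $uc=0$ and $u=0$.
\end{proof}

Let $X$ be as in either main theorem, mapped to a split family. Let $\Psi\subset\Phi$ consist of the $\sigma$ with $0<\mathrm{rank}\,\EE_\sigma<m$. Then $\check X$ is a product over $\Psi$ of Grassmannians or Lagrangian Grassmannians, with quotients $\CQ_\sigma$. By \cite{Mum}, the Chern numbers of the $\EE_\sigma$ on $\ol X$ are those of the $\CQ_\sigma$ multiplied by a constant $\mathrm{vol}(X)>0$. In type A let $t_{\sigma,T}$ be given by Proposition \ref{Segre relation}, and in type C put $t_{\sigma,T}=0$.

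\begin{proposition}\label{proportionality}
For every polynomial $P$ of degree $n+1$ in the Chern classes of the $\EE_\sigma$ with $\sigma\in\Psi$,
\begin{equation*}
    \lim_{T\to\infty}\hat P(\FF_\sigma(t_{\sigma,T}))\cdot\ol X=\mathrm{vol}(X)\,\hat P(\ol\CQ_\sigma)\cdot\check X.
\end{equation*}
\end{proposition}

\begin{proof}
\textbf{Step 1.} In type A, $P$ vanishes in $H^*(\check X)$. It therefore lies in the ideal generated by the $s_j(\EE_\sigma)$ with $j>m-\mathrm{rank}\,\EE_\sigma$. Proposition \ref{Segre relation} and \eqref{dual Segre} give the assertion.

\textbf{Step 2.} Let $X$ be a Siegel modular variety. The same argument applies to $P\in(s_{g+1},s_{g+2},\dots)$. The classes $\hat q_j(\FF)$ are flat by Lemmas \ref{archimedean} and \ref{special fiber}. Esnault and Viehweg \cite{EV} proved that $q_k(\EE)=0$ in $\mathrm{CH}^*(\ol X)_\QQ$. By Lemma \ref{flat lemma}, the left side therefore vanishes for $P\in I^2$. So does the right side, by \eqref{harmonic}. Lemma \ref{algebra} gives the assertion.

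\textbf{Step 3.} Consider any split family of type C. Choose a totally real extension $F'$ in which $\mathfrak c$ becomes a square $\mathfrak b^2$. The lattice $\Lambda\otimes_{\CO_F}\mathfrak b^{-1}$ is unimodular, hence isometric to $\CO_{F'}^{2g}$. After finite covers, its split family $X''$ receives maps from both our family and the Siegel modular variety.

Let $\sigma'$ extend $\sigma$. For large $T$, the bundle $\FF_{\sigma'}$ restricts to $\FF$ on the Siegel variety. On our family it restricts to $\FF_\sigma$ with the lattice multiplied by $\sigma'(\mathfrak b)^{-1}$ and the metric multiplied by $\Nm(\mathfrak b)^{1/[F':\QQ]}$. This is a twist by a constant line of degree zero, which affects no intersection number.

For $k\ge g$, let $Y$ be the $k$-fold fiber product of $\PP(\EE_{\sigma'})$ over $\ol X{}''$. Let $\check Y$ be the analogous variety over $\mathrm{LG}_g$, of dimension $\nu=N+k(g-1)$. For $L=\sum a_i\eta_i$ with $a_i>0$, the class $\hat c_1(\ol L_T)^{\nu+1}$ is flat. Indeed, at infinity the metrized bundle is locally pulled back from a manifold of dimension $\nu$. On the special fibers, the relations of $H^*(\check Y)$ hold by Lemma \ref{special fiber}.

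Take for $Z'$ the pull-back of $Y$ to the Siegel variety. Since $\check Y\to(\PP^{2g-1})^k$ is generically finite onto its image, $\deg_LZ'>0$. Metrize $L$ by $\FF_{\sigma'}$. Step 2 and \eqref{Segre} show that $\ol L{}_T^{\,\nu+1}\cdot Z'/\deg_LZ'$ tends to the corresponding ratio $\kappa_L$ on $\check Y$. By Proposition \ref{constancy} and Lemma \ref{flat lemma},
\begin{equation*}
    \hat c_1(\ol L_T)^{\nu+1}\hat Q\cdot W\longrightarrow\kappa_L\int_Wc_1(L)^\nu Q
\end{equation*}
for every interior $W\to Y$. On varieties mapping to $\check Y$, the same formula holds exactly.

Finally, a monomial of degree $n+1=|\Psi|N+1$ in Segre classes has degree at least $N+1$ in some $\sigma$. By \eqref{Segre}, up to geometric Chern numbers its $\sigma$-part is the push-forward of a monomial of degree at least $\nu+1$ in the $\hat\eta_i$, for some $k\ge g$. Such a monomial is a combination of multiples of the classes $\hat c_1(\ol L_T)^{\nu+1}$. Both sides of the proposition are thus given by the same geometric Chern numbers.
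\end{proof}

\subsection{Proof of the main theorems}
Write $z_F=\zeta_F'/\zeta_F$, and let $\gamma$ be Euler's constant. Let $\chi$ be an Artin character on which complex conjugation acts by $(-1)^l$, where $l\ge2$, and let $\mathfrak f(\chi)$ be its conductor. The functional equation gives
\begin{equation}\label{functional equation}
    \frac{L'}L(l,\chi^\vee)+\frac{L'}L(1-l,\chi)=\chi(1)\big(\log2\pi+\gamma-\CH_{l-1}\big)-\log\mathfrak f(\chi).
\end{equation}

On a modular curve, the Bost--K\"uhn formula \cite{Kuh} states that $\hat c_1(\ol\EE)^2/\deg\EE=-z_\QQ(-1)-\frac12$. By Proposition \ref{local formula} and the definition of $u_T$, this ratio also equals
\begin{equation*}
    \frac12-2u_T+\sum_{p\le T}\Big(\frac1{p-1}-\frac1{p^2-1}\Big)\log p.
\end{equation*}
Using \eqref{functional equation}, we obtain
\begin{equation}\label{calibration}
    \sum_{p\le T}\frac{\log p}{p-1}-2u_T\longrightarrow-z_\QQ(-1)-z_\QQ(2)-1=-\log2\pi-\gamma.
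\end{equation}

Now let $P$ be as in Proposition \ref{proportionality}, and write $P=\sum_{l,\sigma}\ch_l(\HH_\sigma)Q_{l,\sigma}$. We pass from $(\FF_\sigma\oplus\FF^\vee_{\bar\sigma})(t_{\sigma,T})$ to $\ol\HH_\sigma$ one place at a time. In the self-dual case, the classes $\ch_l(\HH_\sigma^\HT)$ vanish on the special fiber. Hence the change at $p$ comes only from $\sum[\HH_\sigma:\HH_\sigma^\HT]_l\,Q_{l,\sigma}$, which is given by Proposition \ref{local formula}. Removing the twists changes a term with $l\ge2$ by $-2u_T\int\ch_{l-1}(\EE_\sigma)Q_{l,\sigma}$.

Put $b_l=\frac12\CH_{l-1}-\log2\pi-\gamma$. In type C, Proposition \ref{proportionality}, \eqref{harmonic} and \eqref{calibration} give the exact formula
\begin{equation}\label{master}
\begin{aligned}
    \frac{\hat P(\ol\EE_\sigma)\cdot\ol X}{\mathrm{vol}(X)}=\sum_{l\ge2,\ \sigma}\int_{\check X}Q_{l,\sigma}\Big(&b_l\,\ch_{l-1}(\EE_\sigma)\\
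    &-\sum_p\log p\ \operatorname*{avg}_{v\mid p}\big(d_\sigma\ch_{l-1}(\EE_\sigma)+\Sigma_{l,\sigma}\big)\Big).
\end{aligned}
\end{equation}
The sum over $p$ converges absolutely.

In type A, the primes that are not good contribute an element of $\Log$ independent of $T$. The terms with $l=1$ are constants times $\int Q_{1,\sigma}$, and these constants can be evaluated at a point $x\in X$. By the last assertion of Proposition \ref{Segre relation}, formula \eqref{master} therefore holds modulo $\Log$ after adding
\begin{equation}\label{degree one}
    \sum_\sigma\dega(\ol\HH_\sigma|_x)\int_{\check X}Q_{1,\sigma}
\end{equation}
to its right side. By Lemma \ref{archimedean}(3), this congruence also holds when $P$ is a multiple of some $c_1(\HH_\sigma)$.

\begin{proof}[Proof of Theorem \ref{main2}]
By \eqref{KS}, we may take $P=c_1(\omega)^{n+1}$. In type A, $P$ is killed by the derivation that shifts all the Chern roots of $\HH_\sigma$. Applying this derivation to the expansion of $P$ gives $m\int Q_{1,\sigma}=0$, so \eqref{degree one} vanishes.

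At a good prime, $d_\sigma=0$ and $\Sigma_{l,\sigma}=\sum_{j\ge1}p^{-jl}\ch_{l-1}(\EE_{\mathrm{Fr}_v^j\sigma})$. Its contribution to $h_\omega(X)$ is therefore
\begin{equation*}
    -\sum_{l\ge2}\sum_{j\ge1}\chi_l(\mathrm{Fr}_p^{-j})\,p^{-jl}\log p.
\end{equation*}
Since $\chi_l$ has rational values, the remaining local terms, the remaining Euler factors and the conductor terms all lie in $\Log$. Hence
\begin{equation*}
    h_\omega(X)\equiv\sum_{l\ge2}\Big(b_l\,\chi_l(1)+\frac{L'}L(l,\chi_l^\vee)\Big)\pmod\Log.
\end{equation*}
On $\check X$ we have $\ch_{l-1}(\EE_{\bar\tau})=(-1)^l\ch_{l-1}(\EE_\tau)$. Thus complex conjugation acts by $(-1)^l$ on each constituent of $\chi_l$, and \eqref{functional equation} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $P=\lambda^{n+1}$, where $\lambda=\sum_\sigma c_1(\EE_\sigma)$ and $n=dN$. In the multinomial expansion of $P$, only one term contributes to $\int Q_{2k,\sigma}\ch_{2k-1}(\EE_\tau)$. For $\tau=\sigma$, it has exponent $N+1$ at $\sigma$ and $N$ elsewhere. For $\tau\ne\sigma$, it has exponents $N+2k$ at $\sigma$, $N+1-2k$ at $\tau$, and $N$ elsewhere. Hence
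\begin{equation*}
    \frac{\int Q_{2k,\sigma}\,\ch_{2k-1}(\EE_\tau)}{(n+1)\int\lambda^n}=\begin{cases}\alpha_k,&\tau=\sigma,\\\beta_k,&\tau\ne\sigma.\end{cases}
\end{equation*}
At every place $v\mid p$, we have $\sum_\sigma d_\sigma=\frac12v(D_F)$ and
\begin{equation*}
    \sum_\sigma\sum_{\substack{j\ge1\\\sigma\equiv\sigma^{p^j}}}\frac{p^{-jl}}{e_\sigma}\log p=\sum_{\mathfrak p\mid p}\frac{\log\Nm\mathfrak p}{\Nm\mathfrak p^l-1},\qquad
    \sum_{\sigma,\tau}\sum_{\substack{j\ge1\\\tau\equiv\sigma^{p^j}}}\frac{p^{-jl}}{e_\sigma}=\frac d{p^l-1}.
\end{equation*}
Formula \eqref{master} and Lemma \ref{archimedean}(2) now give
\begin{equation*}
\begin{aligned}
    h_{\underline\omega_A}(X)=\frac g2\log D_F+\sum_k\Big(&\alpha_k\big(d\,b_{2k}+z_F(2k)\big)+\beta_k\big(d\,z_\QQ(2k)-z_F(2k)\big)\\
    &-\frac{\alpha_k+\beta_k}2\log D_F\Big).
\end{aligned}
\end{equation*}
Shifting the Chern roots in $c_1^{N+1}=\sum2\,\ch_{2k}Q_{N+1,k}$ shows that $\sum_k\alpha_k=g/2$. The right side is therefore
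\begin{equation*}
    \sum_k\Big((\alpha_k-\beta_k)\big(d\,b_{2k}+z_F(2k)+\tfrac12\log D_F\big)+d\,\beta_k\big(b_{2k}+z_\QQ(2k)\big)\Big).
\end{equation*}
By \eqref{functional equation}, $d\,b_{2k}+z_F(2k)+\frac12\log D_F=-Z_k(F)$, and likewise for $\QQ$. This proves the theorem.
\end{proof}

\end{document}
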